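# Singularities of convex hypersurfaces of prescribed Gaussian curvature in Riemannian manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract:** We prove that a convex hypersurface of prescribed positive Gaussian curvature in an arbitrary Riemannian $(n+1)$-manifold is smooth outside a closed set of zero $(n-1)$-dimensional Hausdorff measure. The exponent is optimal. We use this to solve the asymptotic Plateau problem for Gaussian curvature in pinched Hadamard manifolds of every dimension, up to a singular set which cannot in general be removed.

## 1 - Introduction.

Throughout, $M$ is a smooth Riemannian manifold of dimension $n+1\geqslant3$, and $\psi$ is a smooth, positive function on its unit tangent bundle $UM$. A **convex hypersurface** $\Sigma$ is locally an open piece of the boundary of a closed, geodesically convex set $K$ with non-empty interior. For a smooth hypersurface bounding a domain, we write $\mathsf N$ for the outward unit normal and $A=\nabla\mathsf N$ for the shape operator. Its **Gaussian curvature** is $\det A$.

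An **inner** (resp. **outer**) **tangent** to $K$ at $P\in\partial K$ is a smooth hypersurface through $P$ bounding a domain which, near $P$, is contained in $K$ (resp. contains $K$). We say that $\Sigma$ has curvature **at least** $\psi$ if every inner tangent satisfies $\det A\geqslant\psi(\mathsf N)$ at the point of contact. It has curvature **at most** $\psi$ if every outer tangent with $A>0$ satisfies $\det A\leqslant\psi(\mathsf N)$ there. When both conditions hold, $\Sigma$ has Gaussian curvature $\psi$ in the **weak sense**. We denote by $\operatorname{Sing}(\Sigma)$ the closed set of points having no neighbourhood in which $\Sigma$ is smooth.

In Euclidean space, weak solutions are well understood. Pogorelov [20] found that they may be singular when $n\geqslant3$. Caffarelli [4] showed that singularities propagate along line segments, and Mooney [18] proved that they fill a set of zero $(n-1)$-dimensional measure. The local theory of Pogorelov and Caffarelli underlies the solution of the Plateau problem by Guan & Spruck [10] and Trudinger & Wang [29], and its extension to arbitrary boundary sets by Smith [27].

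Much less is known in variable curvature. Labourie [12] developed a theory for surfaces using pseudo-holomorphic curves. In higher dimensions, Smith [24], [25], [26] solved the Plateau problem with an outer barrier in Hadamard manifolds, using estimates which start from a smooth, compact boundary. He explains in [26] that the lack of totally geodesic hypersurfaces obstructs the Perron method. For the asymptotic Plateau problem, existence is known in hyperbolic space ([21], [11]; see [17], [30] for recent work on other curvature functions) and in pinched Hadamard $3$-manifolds ([12], [28]). The higher dimensional results of [28] replace Gaussian curvature by special Lagrangian curvature, for which a local compactness theory is available.

We provide the missing local theory for Gaussian curvature. Call a function **strictly convex** if it is smooth with positive definite Hessian. Say that hypersurfaces **converge** if they are locally the graphs of uniformly Lipschitz, uniformly convergent functions. This holds for the boundaries of convex sets which converge in the Hausdorff sense to a set with non-empty interior.

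**Theorem 1.1**

*Let $\Sigma\subseteq M$ be a convex hypersurface of Gaussian curvature $\psi$ in the weak sense. Then:*

*(i) $\mathcal H^{n-1}(\operatorname{Sing}(\Sigma))=0$, and the $\delta$-neighbourhood of $\operatorname{Sing}(\Sigma)$ in $\Sigma$ locally has volume $O(\delta)$;*

*(ii) the restriction to $\operatorname{Sing}(\Sigma)$ of a strictly convex function has no local maximum; and*

*(iii) $\Sigma$ is locally a limit of smooth, convex hypersurfaces of Gaussian curvature $\psi$. Whenever smooth, convex hypersurfaces of Gaussian curvature $\psi_m$ converge to $\Sigma$, with $\psi_m\to\psi$ smoothly, the convergence is smooth away from $\operatorname{Sing}(\Sigma)$.*

*Remark:* There is no hypothesis on the curvature of $M$. The exponent in (i) is optimal for every $n\geqslant3$, since Mooney [18] constructs solutions of $\det D^2u=1$ whose singular sets have dimension arbitrarily close to $n-1$.

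Suppose now that $M$ is a Hadamard manifold with sectional curvature in $[-b^2,-1]$. For a closed set $X\subseteq\partial_\infty M$, let $\hat X$ be the smallest closed, convex set containing every geodesic with both ends in $X$. Like every closed, convex set, $\hat X$ is the closure of a totally geodesic submanifold ([6], Theorem 1.6), and so it has a dimension. We say that $\Sigma$ **spans** $X$ if it bounds a closed, convex set with non-empty interior and with ideal boundary $X$.

**Theorem 1.2**

*Let $M$ be a Hadamard manifold with sectional curvature in $[-b^2,-1]$. Let $X$ be a proper, closed subset of $\partial_\infty M$ with at least two points, and let $0<k<1$. Then $X$ is spanned by a convex hypersurface of constant Gaussian curvature $k$ in the weak sense if and only if*
$$\dim\hat X>n/2.$$
*Every such hypersurface is smooth outside a closed subset of $\hat X$ of zero $\mathcal H^{n-1}$-measure. When solutions exist, one of them is invariant under all isometries preserving $X$.*

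*Remark:* The condition holds whenever $X$ has non-empty interior, which is the classical setting. No regularity is required of $X$. If $X$ is the limit set of a torsion-free, convex cocompact group, then the invariant solution projects to a compact hypersurface in the quotient.

The same method extends the existence theorem of [27] from Euclidean space to all Hadamard manifolds.

**Theorem 1.3**

*Let $M$ be a Hadamard manifold, and let $\hat K$ be a compact, convex set whose boundary has curvature at least $\psi$. Let $X\subseteq\partial\hat K$ be a closed set whose closed convex hull $\hat X$ has non-empty interior. There exists a compact, convex set $K$ such that:*

*(i) $\hat X\subseteq K\subseteq\hat K$;*

*(ii) $\partial K\setminus X$ has Gaussian curvature $\psi$ in the weak sense; and*

*(iii) $\partial K\setminus X$ is smooth outside a relatively closed set which lies in $\hat X$ and has zero $\mathcal H^{n-1}$-measure.*

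Three natural strengthenings of these results are false.

**Theorem 1.4**

*(i) For $n\geqslant4$ and $k>0$, there are Hadamard manifolds, with sectional curvature arbitrarily close to $-1$, containing a convex hypersurface of Gaussian curvature $k$ in the weak sense which is singular but contains no geodesic segment.*

*(ii) For $n\geqslant3$, there are data for Theorem 1.2 which admit three distinct smooth solutions.*

*(iii) For $n\geqslant3$, there are data for Theorem 1.2, with $X$ having non-empty interior, which admit no smooth solution.*

Mooney's proof starts from the line segment through each singular point, and Theorem 1.4 (i) shows that no analogous geodesic need exist in a Riemannian manifold (compare the behaviour of convex hulls found by Lytchak & Petrunin [15]). We therefore argue differently. We push $\Sigma$ outwards by the least amount which makes its principal curvatures at least $\delta$. This moves it a distance $O(\delta)$ and, by a cancellation coming from contact geometry, changes its total curvature by only $O(\delta)$. The part which has moved now carries total curvature $O(\delta)$, so it did so before, and it therefore has volume $O(\delta)$. On the other hand, an interior estimate shows that every singular point has to move a distance comparable to $\delta$.

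The material is arranged in the following order:

(a) Section 2 describes weak solutions in coordinates, and Section 3 proves the interior estimate;

(b) Section 4 approximates weak solutions by smooth ones;

(c) Section 5 proves the volume estimate, and Section 6 deduces Theorem 1.1;

(d) Sections 7, 8 and 9 prove Theorems 1.3, 1.2 and 1.4 respectively; and

(e) Section 10 compares these results with earlier ones.

## 2 - Weak Solutions in Coordinates.

Fix a chart $(x,z)\in\mathbb R^n\times\mathbb R$ with Christoffel symbols $\Gamma$. For $p,e\in\mathbb R^n$ and $\xi\in\mathbb R^{n+1}$, define the quadratic forms
$$\Theta(x,z,p)(\xi)=\Gamma^{n+1}(\xi,\xi)-\sum_{k=1}^np_k\Gamma^k(\xi,\xi),\qquad\Psi(x,z,p)(e)=\Theta(x,z,p)(e,p\cdot e).$$
For a function $w(x)$, set
$$F_w(x,z)=w(x)-z,\qquad H[w]=D^2w+\Psi(x,w,Dw).$$
If $\xi$ has horizontal component $e$, then $\operatorname{Hess}F_w(\xi,\xi)=D^2w(e,e)+\Theta(x,z,Dw)(\xi)$. We always view the graph of $w$ as the boundary of its epigraph. Its second fundamental form is then $H[w]/\|dF_w\|$, and the equation $\det A=\psi(\mathsf N)$ takes the form
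$$\det(H[w])^{1/n}=f(x,w,Dw),$$
with $f$ smooth and positive. Moreover, if $H[w](x)\geqslant\delta\operatorname{Id}$, then at every point $(x,z)$,
$$\operatorname{Hess}F_w(\xi,\xi)\geqslant\delta|e|^2-C\big(|F_w||\xi|^2+|dF_w(\xi)||\xi|\big),\tag{2.1}$$
where $C$ depends only on the chart and on a bound for $Dw$.

Inner and outer tangents correspond to smooth functions touching $w$ from above and from below. Our curvature bounds are thus viscosity inequalities, and they pass to limits (c.f. [7]).

We call a Lipschitz function $w$ **$\delta$-convex** if $H[\varphi]\geqslant\delta\operatorname{Id}$ wherever a smooth function $\varphi$ touches $w$ from above. A finite-valued supremum of uniformly Lipschitz, $\delta$-convex functions is $\delta$-convex. Since $\Psi$ is bounded for bounded $p$, every $\delta$-convex function is semiconvex. It is therefore twice differentiable almost everywhere, with $H[w]\geqslant\delta\operatorname{Id}$.

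We will also use the following standard fact. If a locally semiconvex function on $M$ has Hessian at least $c>0$ almost everywhere, then its mollifications in a chart are eventually strictly convex on compact sets.

**Lemma 2.1**

*A Lipschitz function is $0$-convex if and only if its epigraph is locally convex.*

**Proof:** Suppose that $\varphi$ touches $w$ from above and that $H[\varphi](e,e)<0$. The geodesic through the point of contact with velocity $(e,D\varphi\cdot e)$ then enters the interior of the epigraph in both directions. This is impossible if the epigraph is locally convex.

Conversely, let $w$ be $0$-convex, let $\gamma$ be a unit speed geodesic of length $l\leqslant1$, and set $g=F_w\circ\gamma$. This function is semiconvex. By Fubini's Theorem and (2.1), for almost every $\gamma$ we have $g''\geqslant-C(|g|+|g'|)$ as measures. Suppose that $g>0$ on $]s,t[$ and that $g(s)=g(t)=0$, and let $m$ be the Lipschitz constant of $g$ on $[s,t]$. Then $g''\geqslant-2Cm$ there. Since $g'(s+)\geqslant0\geqslant g'(t-)$, this gives $m\leqslant2Cml$, which is impossible for small $l$. Thus almost every short geodesic with endpoints in the epigraph stays in it, and by continuity they all do. $\square$

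**Lemma 2.2**

*Let $u_1,u_2$ be Lipschitz and let $\eta>0$. Suppose that the graph of $u_2$ has curvature at most $\psi$, and that wherever a smooth $\varphi$ touches $u_1$ from above,*
$$H[\varphi]\geqslant\eta\operatorname{Id},\qquad\det(H[\varphi]-\eta\operatorname{Id})^{1/n}\geqslant f(x,\varphi,D\varphi).$$
*Then $u_1-u_2$ has no local maximum with value $0$.*

**Proof:** Suppose that there is one at the origin. Apply Lemma 3.1 and Theorem 3.2 of [7] to $u_1(x)-|x|^4-u_2(y)-j|x-y|^2$. We obtain points $x_j,y_j\to0$, a limiting superjet $(p_j,X_j)$ of $u_1$ at $x_j$, and a limiting subjet $(q_j,Y_j)$ of $u_2$ at $y_j$, such that $p_j-q_j\to0$ and $X_j\leqslant Y_j+o(1)$. The gradients are bounded. Hence, for large $j$, the corresponding values $H_1$ and $H_2$ of $H$ satisfy $H_2\geqslant(H_1-\eta\operatorname{Id})+\frac\eta2\operatorname{Id}$. By superadditivity of $\det^{1/n}$,
$$f(y_j,u_2(y_j),q_j)\geqslant\det(H_2)^{1/n}\geqslant f(x_j,u_1(x_j),p_j)+\eta/2.$$
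This fails for large $j$. $\square$

## 3 - Second Order Bounds.

The following estimate of Pogorelov type is essentially that of Appendix A of [24]. We include the proof because $\psi$ here depends on the normal.

**Proposition 3.1**

*Let $\Omega\subseteq M$ be compact, let $\varphi$ be a strictly convex function and $Y$ a smooth vector field near $\Omega$, and let $\epsilon>0$. There exist $\alpha,C>0$, depending only on these data and on the $C^2$ norm of $\log\psi$ over $\Omega$, with the following property. If $\Sigma\subseteq\Omega$ is a smooth, compact hypersurface, possibly with boundary, such that $A>0$, $\det A=\psi(\mathsf N)$ and $\langle Y,\mathsf N\rangle\geqslant\epsilon$, then*
$$\max_\Sigma\varphi_+^\alpha\|A\|\leqslant C\Big(1+\max_{\partial\Sigma}\varphi_+^\alpha\|A\|\Big).$$

**Proof:** Let $\lambda_1\geqslant\dots\geqslant\lambda_n$ be the principal curvatures, and set $T=\sum1/\lambda_i$ and $s=\langle Y,\mathsf N\rangle$. Over $\{\varphi>0\}$, consider
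$$\Phi=\log\lambda_1+\alpha\log\varphi-\beta s.$$
It suffices to bound $\varphi\lambda_1$ at an interior maximum $P$ of $\Phi$ at which $\lambda_1\geqslant1$. Diagonalise $A$ at $P$, and extend the frame by radial parallel transport. We may replace $\lambda_1$ in $\Phi$ by the smooth function $a=A(e_1,e_1)$. The constants below do not depend on $\alpha$ or $\beta$.

Let $\zeta\in T\Sigma$ be the gradient of $\log\psi$ along the fibre of $UM$ at $\mathsf N$. At $P$, define $\Delta h=\sum h_{;ii}/\lambda_i-\zeta^kh_{;k}$. Differentiating the equation gives
$$\sum_i\frac{A_{ii;k}}{\lambda_i}=\lambda_k\zeta^k+O(1),\qquad\sum_i\frac{A_{ii;11}}{\lambda_i}=\sum_{i,j}\frac{A_{ij;1}^2}{\lambda_i\lambda_j}+\sum_k\zeta^kA_{k1;1}+O(\lambda_1^2).$$
The Codazzi and Gauss equations give
$$A_{ij;k}=A_{kj;i}+O(1),\qquad A_{11;ii}=A_{ii;11}+\lambda_1\lambda_i(\lambda_1-\lambda_i)+O(\lambda_1).$$
In the double sum we keep the terms where $i=1$ or $j=1$. Since $2A_{1i;1}^2\geqslant\frac32a_{;i}^2-C$, we obtain
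$$\Delta\log a\geqslant\frac12\sum_{i\geqslant2}\frac{a_{;i}^2}{a^2\lambda_i}-C(\lambda_1+T).$$
Next, $s_{;i}=\lambda_iY^i+O(1)$ and $s_{;ii}=\sum_kY^kA_{ii;k}-\lambda_i^2s+O(1+\lambda_i)$. The terms $\lambda_k\zeta^kY^k$ cancel in $\Delta s$. Using also the strict convexity of $\varphi$, we find that
$$-\Delta s\geqslant\epsilon\lambda_1-C(1+T),\qquad\Delta\varphi\geqslant cT-C,$$
for some $c>0$. Since $\nabla\Phi=0$ at $P$,
$$\alpha\sum_{i\geqslant2}\frac{\varphi_{;i}^2}{\varphi^2\lambda_i}\leqslant\frac2\alpha\sum_{i\geqslant2}\frac{a_{;i}^2}{a^2\lambda_i}+\frac{C\beta^2}\alpha(\lambda_1+T).$$
For $\alpha\geqslant4$, the inequality $\Delta\Phi\leqslant0$ therefore yields
$$\Big(\beta\epsilon-C-\frac{C\beta^2}\alpha\Big)\lambda_1+\Big(\frac{c\alpha}\varphi-C(1+\beta)-\frac{C\beta^2}\alpha\Big)T\leqslant C\beta+\frac{C\alpha}\varphi+\frac{C\alpha}{\varphi^2\lambda_1}.$$
Choose $\beta$, and then $\alpha$, so that both coefficients on the left are at least $1$. Multiplying by $\varphi$ now bounds $\varphi\lambda_1$. $\square$

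Where $A$ is bounded, the equation is uniformly elliptic and concave. The Evans–Krylov and Schauder estimates (see [9]) then give interior bounds of all orders. Taking $Y=-\partial_z$, we obtain:

**Corollary 3.2**

*Let $\Sigma_m$ be smooth, convex graphs over a closed ball, of Gaussian curvature $\psi_m$, where $\psi_m\to\psi$ smoothly. Suppose that they converge to $\Sigma$, and let $\varphi$ be strictly convex near $\Sigma$. If the shape operators of $\Sigma_m$ are uniformly bounded along $\partial\Sigma_m\cap\{\varphi>0\}$, then the convergence is smooth near every interior point of $\Sigma$ at which $\varphi>0$.*

## 4 - Smooth Approximation.

Let $\Sigma\subseteq\partial K_0$ have Gaussian curvature $\psi$ in the weak sense, and let $P\in\Sigma$. Choose normal coordinates about $P$ whose $z$-axis points into the interior of $K_0$, so that $\Sigma$ is a Lipschitz graph near $P$. Our goal in this section is:

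**Proposition 4.1**

*In these coordinates, near $P$, $\Sigma$ is a limit of smooth, convex graphs of Gaussian curvature $\psi$.*

We avoid boundary estimates by closing $\Sigma$ up and viewing it as the solution of an obstacle problem. For small $\rho>0$, multiply the metric by $\rho^{-2}$ and use normal coordinates $y$ centred on the point $(0,\rho)$. In this section, $B_s$ denotes the ball $\{|y|\leqslant s\}$. Then $|P|=1$, and $B_{2a}\subseteq K_0$ for some $a\in\,]0,1/2[$ independent of $\rho$. As $\rho\to0$, the metric over $B_4$ tends smoothly to the Euclidean metric. The rescaled prescribed curvature, which we still call $\psi$, satisfies
$$\|\psi^{1/n}\|_{C^1}=O(\rho).$$
We take $\rho$ small. The spheres $\partial B_s$ for $s\leqslant3$ then have $A>0$ and Gaussian curvature $G>\psi$.

Below, $c$ and $C$ are positive constants depending only on $a$ and $n$. If $K$ is convex and $B_a\subseteq K\subseteq B_3$, then its tangent cone at $y\in\partial K$ contains every direction within angle $c$ of $-y$. Thus $\partial K$ is a uniformly Lipschitz radial graph, and every inner tangent $\{F=0\}$ at $y$, with $F<0$ on the inside, satisfies
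$$dF(y)\geqslant c|dF|.\tag{4.1}$$

The first lemma is a barrier theorem of the kind proved by Gerhardt [8].

**Lemma 4.2**

*Let $\psi_1$ be smooth and positive, with $\psi_1>G$ over $\partial B_a$ and $\psi_1<G$ over $\partial B_3$. There is a convex set between $B_a$ and $B_3$ whose boundary is smooth and has Gaussian curvature $\psi_1$.*

**Proof:** Set $\psi_0=Ge^{1-|y|}$ and $\psi_t=(1-t)\psi_0+t\psi_1$. Consider radial graphs in $\{a\leqslant|y|\leqslant3\}$ with $A>0$ and $\det A=\psi_t$. At a maximum of $|y|$ we have $\det A\geqslant G$, and at a minimum $\det A\leqslant G$. Such a graph therefore never meets $\partial B_a$ or $\partial B_3$, and for $t=0$ it is the unit sphere. The linearisation of $\log\det A-\log\psi_0$ at this sphere has the form $-a^{ij}\partial_i\partial_j+b^i\partial_i+1$, with $(a^{ij})>0$, and is invertible.

Each of these graphs bounds a convex set. Indeed, amongst pairs of interior points, those joined by a geodesic lying in the interior form an open and closed subset. Thus (4.1) and Proposition 3.1, with $\varphi=1+|y|^2$ and $Y=y$, give bounds of all orders which are uniform in $t$. In particular, $A$ is uniformly positive. The degree of Li [14] for fully nonlinear elliptic equations is therefore defined and independent of $t$. It equals $\pm1$ at $t=0$, and so there is a solution at $t=1$. $\square$

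**Lemma 4.3**

*Let $Z\supseteq B_a$ be closed. There is at most one closed, convex set $K$ with $Z\subseteq K\subseteq B_3$ whose boundary has curvature at least $\psi$ everywhere and at most $\psi$ outside $Z$.*

**Proof:** Let $\Phi_t$ be the flow of $V=(16-|y|^2)y$, and define $t_0$ by $\Phi_{t_0}(B_a)=B_3$. We first show that this flow increases curvature. Let $\{F=0\}$ be an inner tangent to $K$ at $y$, with $\|dF\|=1$ there, and let $e$ be tangent to it. Set $F_t=F\circ\Phi_t^{-1}$, $y_t=\Phi_t(y)$ and $e_t=D\Phi_te$. Then
$$\frac d{dt}\operatorname{Hess}F_t(e_t,e_t)=-dF_t\big((\mathcal L_V\nabla)(e_t,e_t)\big).$$
As $\rho\to0$, the Lie derivative $\mathcal L_V\nabla$ of the connexion tends uniformly to $D^2V$, and $D^2V(e,e)=-2|e|^2y-4(y\cdot e)e$. Now $dF_t(e_t)=0$. Since $dF_t(V)$ is constant along the flow, (4.1) gives $dF_t(y_t)\geqslant c$. Hence, for small $\rho$ and $0\leqslant t\leqslant t_0$,
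$$\operatorname{Hess}F_t(e_t,e_t)\geqslant A(e,e)+ct\|e\|^2.$$
Both $\|dF_t\|$ and $\|e_t\|/\|e\|$ lie in $[e^{-Ct},e^{Ct}]$. Let $A_t$ and $\mathsf N_t$ be the shape operator and normal of $\{F_t=0\}$ at $y_t$. For some $c'>0$, we thus have $A_t\geqslant c't\operatorname{Id}$ and
$$\det(A_t-c't\operatorname{Id})^{1/n}\geqslant e^{-3Ct}\big(\psi(\mathsf N)^{1/n}+ct/2\big)\geqslant\psi(\mathsf N_t)^{1/n}.\tag{4.2}$$
The last inequality holds because $\mathsf N_t$ is within $Ct$ of $\mathsf N$ and $\|\psi^{1/n}\|_{C^1}$ is small.

Now let $K'$ be a second such set, and suppose that $K'\not\subseteq K$. There is a least $t\in\,]0,t_0]$ for which $K'\subseteq\Phi_t(K)$. The two boundaries then touch at a point outside $K$, and so outside $Z$. In polar coordinates, (4.2) contradicts Lemma 2.2. Thus $K'\subseteq K$, and symmetrically $K\subseteq K'$. $\square$

**Proof of Proposition 4.1:** The boundary of $K=K_0\cap B_2$ has curvature at least $\psi$, since each inner tangent is an inner tangent to $K_0$ or to $B_2$. Let $\mathcal C$ be a closed cone with vertex at the origin and with $P$ in its interior, so narrow that $\mathcal C\cap\partial K$ misses $\partial B_2$. Set
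$$U=\operatorname{Int}(B_{2a})\cup(\operatorname{Int}(K)\setminus\mathcal C),\qquad Z=\overline U.$$
Then $U$ is connected, $P\notin Z$, and $K$ satisfies the conditions of Lemma 4.3.

Choose a smooth $\beta\geqslant0$ with $\{\beta>0\}=U$. For large $m$, Lemma 4.2 provides a convex set $K_m$ whose boundary is smooth with Gaussian curvature $\psi+m\beta$. Let $K_\infty$ be the Hausdorff limit of a subsequence. Its boundary has curvature at least $\psi+t\beta$ for every $t>0$, and at most $\psi$ outside $Z$. It therefore has no inner tangent at any point of $U$. Points with inner tangents are dense in $\partial K_\infty$, so $\partial K_\infty$ misses $U$. By connectedness, $Z\subseteq K_\infty$, and Lemma 4.3 gives $K_\infty=K$.

Near $P$, the hypersurfaces $\partial K_m$ have Gaussian curvature $\psi$. They are uniformly Lipschitz graphs in the original coordinates, because every $K_m$ contains the same ball centred on the $z$-axis. $\square$

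## 5 - The Volume Estimate.

We return to the coordinates $(x,z)$, and $B_r$ now denotes the closed ball of radius $r$ in $\mathbb R^n$. Let $u:B_r\to\mathbb R$ be $L$-Lipschitz, with $u(0)=0$, and suppose that its graph is convex with curvature at least $\psi$. All gradients below satisfy $|p|\leqslant L+3$. Fix $\Lambda$ such that $\|\Psi\|\leqslant\Lambda-1$ in this range.

The function $q=s(|x|^2-\rho^2)$, where $|s|\leqslant1/2$ and $0\leqslant\rho\leqslant r$, has $C^1$ norm $O(|s|r)$. We take $r\leqslant1$ so small that adding $q$ to a function changes $\Psi$ by at most $|s|$. Then, for every $(L+2)$-Lipschitz function $w$ close to $u$,
$$w\text{ is }\delta\text{-convex}\quad\Longrightarrow\quad w+q\text{ is }(\delta+2s-|s|)\text{-convex}.\tag{5.1}$$
For small $\delta>0$, let $v=v_\delta$ be the supremum of all $(L+2)$-Lipschitz, $\delta$-convex functions $w$ on $B_r$ such that $u-\delta r^2\leqslant w\leqslant u$. By (5.1), this family contains $u+\delta(|x|^2-r^2)$. It therefore also contains $v$. Set
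$$E_\delta=\{v<u\}.$$

**Proposition 5.1**

*There exists $C$ such that $\operatorname{Vol}(E_\delta\cap B_{r/2})\leqslant C\delta$ for all small $\delta$.*

Let $m_I$ range over the minors of an $n\times n$ matrix, including the constant $1$. Given $c_I\in C_c^\infty(\mathbb R^{2n+1})$, consider the operator
$$\mathcal P[w]=\sum_Ic_I(y,w,Dw)\,m_I(D^2w).\tag{5.2}$$
Its integral is Lipschitz with respect to the uniform norm. The mechanism is Rumin's differential [22], as used for valuations by Bernig & Bröcker [2].

**Lemma 5.2**

*There exists $C$, depending only on $\mathcal P$, such that if $w_0,w_1\in C^{1,1}(\mathbb R^n)$ and $\|D^2w_i\|\leqslant1$, then*
$$\Big|\int\mathcal P[w_1]\,dy-\int\mathcal P[w_0]\,dy\Big|\leqslant C\sup|w_1-w_0|.$$

**Proof:** By mollification and dominated convergence, we may assume that both functions are smooth. Let $(y,w,q)$ be the coordinates of the space of $1$-jets, and let $\theta=dw-q\cdot dy$. There is a compactly supported $n$-form $\omega$ such that $\mathcal P[w]\,dy=(j^1w)^*\omega$ for all $w$.

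On the exterior algebra generated by the $dy_i$ and $dq_i$, multiplication by $d\theta$ is an isomorphism from degree $n-1$ to degree $n+1$. Hence $d\omega=d\theta\wedge\xi+\theta\wedge\eta_0$ for some compactly supported forms $\xi$ and $\eta_0$. Replace $\omega$ by $\omega-\theta\wedge\xi$. This does not change $(j^1w)^*\omega$, and now $d\omega=\theta\wedge\eta$, where $\eta=\eta_0+d\xi$.

Set $w_t=(1-t)w_0+tw_1$. The map $(t,y)\mapsto j^1w_t(y)$ pulls $\theta$ back to $(w_1-w_0)\,dt$. By Stokes' Theorem,
$$\int\mathcal P[w_1]\,dy-\int\mathcal P[w_0]\,dy=\int_0^1\!\!\int(w_1-w_0)\,(j^1w_t)^*\eta\;dt.$$
The forms $(j^1w_t)^*\eta$ are uniformly bounded and are supported in a fixed ball. $\square$

We apply this after a Legendre transform, which accounts for the curvature carried by edges and corners. For $w\in\{u,v\}$, the function $w+\frac{\Lambda-1}2|x|^2$ is convex. Consequently,
$$w^*(y)=\max_{x\in B_r}\Big(x\cdot y-w(x)-\frac\Lambda2|x|^2\Big)$$
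is $C^{1,1}$ on $\mathbb R^n$, with $0\leqslant D^2w^*\leqslant\operatorname{Id}$. Moreover, $0\leqslant v^*-u^*\leqslant\delta$. Given $y$, set
$$x=Dw^*(y),\qquad z=x\cdot y-w^*(y)-\frac\Lambda2|x|^2,\qquad p=y-\Lambda x.\tag{5.3}$$
Then $x$ is the maximising point, $z=w(x)$, and
$$w(x+h)\geqslant w(x)+p\cdot h-\frac\Lambda2|h|^2.\tag{5.4}$$
Suppose that $|x|\leqslant3r/4$. If $w=u$, then $|p|\leqslant L$. If $w=v$, then taking $|h|=\sqrt\delta$ in (5.4) gives $|p|\leqslant L+(1+\Lambda)\sqrt\delta$, which is less than $L+1$ for small $\delta$.

**Lemma 5.3**

*Suppose that $Dw^*$ is differentiable at $y$ and that $|x|\leqslant3r/4$. Set $Q=D^2w^*(y)$ and*
$$S=\operatorname{Id}+Q^{1/2}\big(\Psi(x,z,p)-\Lambda\operatorname{Id}\big)Q^{1/2}.$$
*Then:*

*(i) $0\leqslant S\leqslant\operatorname{Id}$;*

*(ii) if $w=u$, then $\det S\geqslant c\det Q$, for some fixed $c>0$; and*

*(iii) if $w=v$ and $v^*(y)>u^*(y)$, then $\det S\leqslant\delta$.*

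**Proof:** (i). The upper bound follows from the choice of $\Lambda$. Let $(x',z',p')$ correspond to $y'=y+te$, and set $\xi=(x'-x,z'-z)$. The geodesic from $(x,z)$ to $(x',z')$ has initial velocity $\xi+\frac12\Gamma(\xi,\xi)+O(t^3)$. By Lemma 2.1, it lies in the epigraph of $w$. Thus, by (5.4),
$$z'-z-p\cdot(x'-x)+\tfrac12\Theta(x,z,p)(\xi)\geqslant-O(|t|^3).$$
Adding the same inequality with the two points exchanged, we obtain
$$(p'-p)\cdot(x'-x)+\Theta(x,z,p)(\xi)\geqslant-O(|t|^3).$$
Now $x'-x=tQe+o(t)$ and $p'-p=t(e-\Lambda Qe)+o(t)$. Applying (5.4) at both points gives $z'-z=p\cdot(x'-x)+O(t^2)$. Dividing by $t^2$ and letting $t\to0$, we find that
$$(e-\Lambda Qe)\cdot Qe+\Psi(x,z,p)(Qe)\geqslant0.$$
This says that $S\geqslant0$ on the image of $Q$. Since $S$ is the identity on the kernel of $Q$, (i) follows.

For the remaining assertions, let $T$ be positive definite and set
$$q_T(x+h)=z+p\cdot h+\tfrac12(T^{-1}-\Lambda\operatorname{Id})(h,h).$$
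If $T>Q$, then $w^*$ lies locally below the quadratic with Hessian $T$ which is tangent to it at $y$. By Legendre duality, $q_T$ touches $w$ from below at $x$. Likewise, if $T<Q$, then $q_T$ touches $w$ from above. Observe that $T^{1/2}H[q_T](x)T^{1/2}\to S$ as $T\to Q$.

(ii). By (i), we may assume that $Q$ is invertible. For $0<T<Q$, the lower curvature bound gives $\det H[q_T](x)\geqslant c$. Now let $T\to Q$.

(iii). We have $v(x)<u(x)$, since otherwise $u^*(y)\geqslant v^*(y)$. Let $T=Q+\epsilon\operatorname{Id}$, and suppose that $H[q_T](x)>\delta\operatorname{Id}$. For small $\eta>0$ and much smaller $\eta'>0$, consider $\tilde q=q_T-\eta|\cdot-x|^2+\eta'$ on a small ball about $x$. It is $\delta$-convex and $(L+2)$-Lipschitz. It lies below $u$, and it lies below $v$ near the boundary of the ball. Replacing $v$ by $\max(v,\tilde q)$ on this ball therefore contradicts the maximality of $v$.

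Thus $H[q_T](x)$ has an eigenvalue no greater than $\delta$, and so $T^{1/2}H[q_T](x)T^{1/2}$ has an eigenvalue no greater than $(1+\epsilon)\delta$. Letting $\epsilon\to0$ and using (i), we obtain $\det S\leqslant\delta$. $\square$

**Proof of Proposition 5.1:** Fix a smooth, compactly supported function $\chi(x,z,p)$ with values in $[0,1]$. We require that it vanish for $|x|\geqslant3r/4$, and that it equal $1$ when $|x|\leqslant r/2$, $z=u(x)$ and $|p|\leqslant L$. The formulae (5.3) define a diffeomorphism of the space of $1$-jets. By the Cauchy–Binet formula,
$$\mathcal P[w^*]:=\chi\det\big(\operatorname{Id}+(\Psi-\Lambda\operatorname{Id})D^2w^*\big)=\chi\det S$$
is therefore of the form (5.2), with coefficients independent of $\delta$.

Let $W=\{u^*<v^*\}$. Almost everywhere outside $W$, the $2$-jets of $u^*$ and $v^*$ agree. Thus, by Lemmas 5.2 and 5.3 (iii),
$$\int_W\mathcal P[u^*]\,dy\leqslant\int_W\mathcal P[v^*]\,dy+C\delta\leqslant C'\delta.$$
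Let $W'=(Du^*)^{-1}(E_\delta\cap B_{r/2})$. If $y\in W'$, then testing the definition of $v^*(y)$ at $x=Du^*(y)$ shows that $y\in W$. Since $Du^*$ is Lipschitz and its image contains $B_{r/2}$, the area formula and Lemma 5.3 (i) and (ii) give
$$c\operatorname{Vol}(E_\delta\cap B_{r/2})\leqslant c\int_{W'}\det D^2u^*\,dy\leqslant\int_W\mathcal P[u^*]\,dy\leqslant C'\delta.\qquad\square$$

## 6 - The Singular Set.

Let $\Sigma$ be as in Theorem 1.1. Near a given point, write it as the graph of $u$ over $B_r$, in the coordinates of Proposition 4.1. We take $r$ so small that this proposition applies over $B_r$. We keep the notation of Section 5, and identify points of $\Sigma$ with their projections.

**Proposition 6.1**

*If $r$ is sufficiently small, then for all small $\delta$ and every singular point $x_0\in B_{r/2}$,*
$$u(x_0)-v_\delta(x_0)\geqslant\delta r^2/16.$$

**Proof:** Suppose that the inequality fails at $x_0\in B_{r/2}$. Set
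$$w=v_\delta-\frac\delta4\Big(|x|^2-\frac{r^2}2\Big).$$
By (5.1), $w$ is $(\delta/4)$-convex. Moreover, $w(x_0)>u(x_0)$, $w<u$ along $\partial B_{3r/4}$, and $|w-u|<2\delta r^2$.

Let $F=F_w$. In (2.1) we have $|\xi|^2\leqslant C(|e|^2+dF(\xi)^2)$, and the constants do not depend on $r$ or $\delta$. If $r$ is small, then there exist $c,\mu>0$ such that
$$\operatorname{Hess}F+\mu\,dF\otimes dF\geqslant c\delta\operatorname{Id}$$
almost everywhere in $\{|F|<2\delta r^2\}$. A mollification $\varphi$ of $e^{\mu F}-1$ is therefore strictly convex near the graph of $u$ over $B_{3r/4}$. It is positive at $(x_0,u(x_0))$ and negative along the boundary of this graph. By Proposition 4.1 and Corollary 3.2, $\Sigma$ is smooth near $x_0$. $\square$

**Proof of Theorem 1.1:** (i). Let $x_0\in B_{r/4}$ be singular, and suppose that $x_0+h\notin E_\delta$, where $|h|\leqslant r/4$. Semiconvexity gives
$$v(x_0)+v(x_0+2h)\geqslant2v(x_0+h)-\Lambda|h|^2.$$
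Since $v\leqslant u$, with equality at $x_0+h$, Proposition 6.1 yields
$$\delta r^2/16\leqslant u(x_0)-2u(x_0+h)+u(x_0+2h)+\Lambda|h|^2.\tag{6.1}$$
The right hand side is at most $C|h|$. The ball of radius $c\delta$ about $x_0$ thus lies in $E_\delta$, for some fixed $c>0$, and the volume bound follows from Proposition 5.1.

Since $u$ is semiconvex, $u(x_0+h)=u(x_0)+u'(x_0;h)+o(|h|)$, where the directional derivative $u'(x_0;h)$ is positively homogeneous in $h$. The right hand side of (6.1) is therefore $o(|h|)$. Fix $T>0$, and let $Z_m$ be the set of singular points $x_0\in B_{r/4}$ such that $B_{T\delta}(x_0)\subseteq E_\delta\cap B_{r/2}$ for all $\delta<1/m$. We have just shown that these sets increase to $\operatorname{Sing}(\Sigma)\cap B_{r/4}$.

Take a maximal family of disjoint balls of radius $T\delta$ centred in $Z_m$. By Proposition 5.1, their number $N$ satisfies $N(T\delta)^{n-1}\leqslant C/T$. The doubled balls cover $Z_m$, and so $\mathcal H^{n-1}(Z_m)\leqslant C/T$, with $C$ independent of $m$ and $T$. We let $m\to\infty$, and then $T\to\infty$.

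(iii). The first assertion is Proposition 4.1. Let $x_0$ be a smooth point, and set $w=u-\eta|x-x_0|^2$. For small $\eta>0$ and large $\mu$, the function $e^{\mu F_w}$ is strictly convex near $(x_0,u(x_0))$, and its restriction to $\Sigma$ has a strict maximum there. After subtracting a suitable constant, we apply Corollary 3.2 over a small ball.

(ii). Suppose that the restriction of a strictly convex $\varphi$ to $\operatorname{Sing}(\Sigma)$ has a local maximum at $P$. By subtracting a small multiple of $d(P,\cdot)^2$, we may assume that this maximum is strict. Let $\Sigma'$ be the part of $\Sigma$ over a small closed ball about $P$. After adding a constant, $\varphi(P)>0$, and $\varphi<0$ at every singular point of $\partial\Sigma'$. By (iii), the smooth approximations of $\Sigma'$ converge smoothly near the compact set $\partial\Sigma'\cap\{\varphi\geqslant0\}$. Corollary 3.2 then shows that $P$ is a smooth point, which is a contradiction. $\square$

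*Remark:* Assertion (ii) also holds for semiconvex functions with Hessian at least $c>0$ almost everywhere. Indeed, we may make the maximum strict and then mollify.

## 7 - The Perron Method.

In this section, $M$ is a Hadamard manifold. Let $Z$ be a closed, convex set with non-empty interior. Let $\mathcal K(Z)$ be the intersection of all closed, convex sets which contain $Z$ and whose boundaries have curvature at least $\psi$. We count $M$ itself as such a set.

**Proposition 7.1**

*The boundary of $\mathcal K(Z)$ has curvature at least $\psi$ everywhere, and at most $\psi$ outside $Z$.*

**Lemma 7.2**

*Let $K$ be closed and convex, and suppose that it has an outer tangent at $P$ with $A>0$. For every neighbourhood $U$ of $P$, there is a closed, convex set $K'\subseteq K$ such that $P\in K\setminus K'\subseteq U$. If $\partial K$ has curvature at least $\psi$, and if $\det A>\psi(\mathsf N)$ at $P$, then we may arrange that $\partial K'$ also has curvature at least $\psi$.*

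**Proof:** Write the tangent as $\{F=0\}$, with $F\leqslant0$ on $K$ near $P$. Replace $F$ by $e^{\mu F}-1-\eta\,d(P,\cdot)^2$, where $\mu$ is large and $\eta>0$ is small. Then $F$ is strictly convex in a small closed ball $B\subseteq U$ about $P$, and it is negative on $(K\cap B)\setminus\{P\}$. Choose $t>0$ such that $F<-t$ on $K\cap\partial B$.

The function equal to $\max(F,-t)$ on $K\cap B$, and to $-t$ on the rest of $K$, is locally convex and therefore convex. Let $K'$ be the set where it equals $-t$. Each inner tangent to $K'$ is an inner tangent to $K$ or to $\{F\leqslant-t\}$. Under the additional hypotheses, we may assume that the level sets of $F$ in $B$ have Gaussian curvature greater than $\psi$, and the last assertion follows. $\square$

**Proof of Proposition 7.1:** The lower curvature bound is preserved by finite intersections and by limits. Since $\mathcal K(Z)$ is a decreasing limit of finite intersections, it satisfies this bound. If the upper bound failed at a point outside $Z$, then Lemma 7.2 would contradict minimality. $\square$

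**Proof of Theorem 1.3:** Take $K=\mathcal K(\hat X)$, so that (i) holds. At a point of $(\partial K\cap\hat X)\setminus X$ there is no outer tangent with $A>0$. Otherwise, Lemma 7.2 applied to $\hat X$ would give a smaller closed, convex set containing $X$. Together with Proposition 7.1, this proves (ii).

Let $\Sigma=\partial K\setminus X$, and suppose that it has a singular point outside $\hat X$. Fix $O\in M$. For small $\epsilon>0$, the function $d(\hat X,\cdot)+\epsilon\,d(O,\cdot)^2$ attains its maximum over the compact set $\operatorname{Sing}(\Sigma)\cup X$ at a point outside $X$. Its Hessian is at least $2\epsilon$, which contradicts Theorem 1.1 (ii). Assertion (iii) now follows from Theorem 1.1 (i). $\square$

## 8 - The Asymptotic Plateau Problem.

Let $M$, $X$ and $k$ be as in Theorem 1.2, and define $R$ by $\tanh^nR=k$. We write $N_t(Z)$ for the closed $t$-neighbourhood of $Z$. For a closed set $Y\subseteq M\cup\partial_\infty M$, let $J(Y)\subseteq M$ be the union of the geodesics joining points of $Y$.

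We use a theorem of Bowditch ([3], Section 2.5), based on Anderson's construction [1]: *there exists $\sigma$, depending only on the pinching, such that the closed convex hull of $J(Y)$ lies in $N_\sigma(J(Y))$.* In particular, the ideal boundary of $\hat X$ is $X$.

**Lemma 8.1**

*Let $Z$ be a closed, convex set of dimension $m$, and let $d$ be the distance to $Z$. Then:*

*(i) $d$ is locally $C^{1,1}$ outside $Z$, the principal curvatures of its level sets lie in $[\tanh d,\,b\coth(bd)]$ almost everywhere, and $\partial N_R(Z)$ has curvature at least $k$; and*

*(ii) if $m\leqslant n/2$, then these level sets have Gaussian curvature at least $1$ almost everywhere.*

**Proof:** (i) is the standard comparison estimate for equidistants of convex sets (c.f. [19]). For (ii), let $\pi$ be the nearest point projection onto $Z$. It is Lipschitz. Its image lies in the $m$-dimensional submanifold $\operatorname{Exp}_O(T_OZ)$, where $O$ is any relatively interior point of $Z$. Let $\pi$ be differentiable at $P\notin Z$. Then $D\pi$ vanishes on a subspace of $(\nabla d)^\perp$ of dimension at least $n-m$. At every point, $\nabla d$ is the gradient of the distance to the foot point. On this subspace, $\operatorname{Hess}d$ therefore agrees with the Hessian of the distance to $\pi(P)$, which is at least $\coth d$. The Gaussian curvature is thus at least $\coth^{n-m}(d)\tanh^m(d)\geqslant1$. $\square$

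**Lemma 8.2**

*If $\partial K$ spans $X$ and has curvature at most $k$, then $K\subseteq N_{R+\sigma}(\hat X)$ and $\dim\hat X>n/2$.*

**Proof:** We begin with an observation. Let $w$ be $C^{1,1}$, with $dw\neq0$. Suppose that its level sets have $A>0$ and $\det A\geqslant k'>k$ almost everywhere. Then $w|_K$ has no local maximum. Indeed, we could otherwise make the maximum strict by subtracting the fourth power of a distance, and then mollify. Since $dw$ is continuous, $\operatorname{Hess}w$ is bounded and $\det^{1/n}$ is concave, this would give outer tangents to $K$ with $A>0$ and $\det A\geqslant k'-o(1)$.

Let $Y_j$ be closed neighbourhoods of $X$ in $M\cup\partial_\infty M$ which decrease to $X$, and let $Z_j$ be the closed convex hull of $J(Y_j)$. The set $K\setminus Z_j$ is bounded, so the distance to $Z_j$ attains its maximum over $K$. By the observation and Lemma 8.1, this maximum is at most $R$. Each point of $K$ thus lies within $R+\sigma$ of a geodesic joining points of $Y_j$. These geodesics subconverge to a geodesic with both ends in $X$, which proves the first assertion.

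Let $d$ be the distance to $\hat X$, fix $O\in M$, and set $\beta=(1+d(O,\cdot)^2)^{1/2}$. By the lower curvature bound, $\beta$ has bounded gradient and Hessian. Suppose that $\dim\hat X\leqslant n/2$. Since $K$ has non-empty interior, $s=\sup_Kd$ is positive, and we have just seen that it is finite. For small $\epsilon>0$, the function $d-\epsilon\beta$ attains its maximum over $K$ at a point where $s/2<d\leqslant s$. By Lemma 8.1, its level sets near this point have $A>0$ and $\det A\geqslant1-O(\epsilon)>k$. This contradicts the observation. $\square$

The next lemma prevents collapse. Its exponent is that of Caffarelli's bound [5] on the dimension of flat pieces.

**Lemma 8.3**

*Suppose that $m=\dim\hat X>n/2$. There is a non-empty open set contained in every closed, convex set $K$ which has $\hat X$ in its interior and whose boundary has curvature at least $k$.*

**Proof:** We may assume that $m\leqslant n$. Near a relatively interior point of $\hat X$, choose coordinates $(x,y)\in\mathbb R^m\times\mathbb R^{n+1-m}$, defined for $|x|,|y|\leqslant1$, in which $\hat X=\{y=0\}$. Set $h=(1-|x|^2)^2$. We claim that $K$ contains $\{|x|<1,\ |y|<t_0h(x)\}$, for some $t_0>0$ independent of $K$.

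Otherwise, $|y|/h(x)$ attains a minimum $t\in\,]0,t_0[$ over the points outside $\operatorname{Int}(K)$ with $|x|<1$. At this point, the zero set of $F=|y|-th(x)$ is an inner tangent to $K$. For a unit vector $e\in\mathbb R^m$, the vector $E=(e,\,tDh(e)\,y/|y|)$ is tangent to it. Since $\{y=0\}$ is totally geodesic, the $y$-components of $\Gamma(\partial_{x_i},\partial_{x_j})$ are $O(|y|)$. Hence
$$\operatorname{Hess}F(E,E)=-tD^2h(e,e)+O\big(t(h+|Dh|)\big).$$
This is non-negative, by convexity of $K$. As $|x|\to1$, however, $h$ and $Dh$ tend to $0$, whilst the second radial derivative of $h$ tends to $8$. Thus $h\geqslant h_0$ at the point of contact, for some fixed $h_0>0$.

The tangent space has a uniformly non-degenerate basis consisting of $m$ vectors of the form $E$ and $n-m$ vectors in the $y$-directions. The Hessian of $F$ is $O(t)$ on the former and $O(1/t)$ on the latter. By Hadamard's inequality, $k\leqslant Ct^{2m-n}$, which is false when $t_0$ is small. $\square$

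**Proof of Theorem 1.2:** Necessity follows from Lemma 8.2. Suppose that $\dim\hat X>n/2$. With $\psi=k$, set
$$K=\bigcap_{0<\epsilon<R}\mathcal K(N_\epsilon(\hat X)).$$
This set is invariant under every isometry preserving $X$. By Lemma 8.1, $\hat X\subseteq K\subseteq N_R(\hat X)$, and so its ideal boundary is $X$. By Lemma 8.3, it has non-empty interior. Passing to the limit in Proposition 7.1, we see that $\partial K$ has curvature at least $k$ everywhere, and at most $k$ outside $\hat X$. At a point of $\hat X$ there is no outer tangent with $A>0$. Otherwise, Lemma 7.2 would give a proper closed, convex subset of $\hat X$ with ideal boundary $X$, whereas every such set contains $J(X)$. Thus $\partial K$ is a solution.

Now let $\Sigma$ be any solution, and let $d$ and $\beta$ be as in the proof of Lemma 8.2. That lemma shows that $d$ is bounded on $\Sigma$. Suppose that its supremum $s$ over $\operatorname{Sing}(\Sigma)$ is positive. For small $\epsilon>0$, the function $\sinh d-\epsilon\beta$ attains its maximum over $\operatorname{Sing}(\Sigma)$ at a point where $d>s/2$. By Lemma 8.1, its Hessian near this point is at least $\sinh(s/2)-C\epsilon>0$. This contradicts Theorem 1.1 (ii). Hence $\operatorname{Sing}(\Sigma)\subseteq\hat X$, and Theorem 1.1 (i) completes the proof. $\square$

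## 9 - Examples.

The first and third constructions below are modelled on Pogorelov's singular solution [20].

**Proof of Theorem 1.4 (i):** Let $d=n-2\geqslant2$. Write the metric of $\mathbb H^{d+1}$ as $ds^2+\cosh^2s\,(dr^2+\sinh^2r\,d\theta^2)$, where $\theta\in S^{d-1}$. Let $\chi$ be a smooth, compactly supported function on this space which equals $s$ near the origin. On $\mathbb H^{d+1}\times\mathbb R^2$, consider the complete metric
$$g_{\mathbb H^{d+1}}+\cosh^2s\,\cosh^2r\,\big(e^{-2t}dx^2+e^{2\epsilon\chi}dt^2\big).$$
When $\epsilon=0$, this is $\mathbb H^{n+1}$. The affine group acts by isometries, transitively on the second factor. The sectional curvature therefore tends uniformly to $-1$ as $\epsilon\to0$. Fix a small $\epsilon>0$.

We seek $K$ in the form $\{s+u(r)\leqslant0\}$, near $r=s=0$. Set
$$W^2=1+\frac{u'^2}{\cosh^2u},\qquad\mu=\frac{u'\tanh r}{\cosh^2u}-\tanh u,\qquad\nu=\frac{u'\coth r}{\cosh^2u}-\tanh u.$$
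For $r>0$, the principal curvatures of $\partial K$ in the directions of $x$, $t$ and $\theta$ are $\mu/W$, $(\mu+\epsilon)/W$ and $\nu/W$. Including the curvature of the profile curve, the equation $\det A=k$ becomes
$$\big(u''-\sinh u\cosh u-2u'^2\tanh u\big)\,\mu\,(\mu+\epsilon)\,\nu^{d-1}=kW^{n+2}\cosh^2u.$$
Let $\alpha=2d/(d+1)\in\,]1,2[$, and substitute $r=\tau^{d+1}$, $u=r^\alpha U$ and $u'=r^{\alpha-1}V$. Then $\mu=\tau^{2d}(V-U+O(\tau))$ and $\nu=\tau^{-2}(V+O(\tau))$. With $\log r$ as time, we obtain the autonomous system
$$\dot\tau=\frac\tau{d+1},\qquad\dot U=V-\alpha U,\qquad\dot V=\frac k{\epsilon(V-U)V^{d-1}}-(\alpha-1)V+O(\tau).$$
It has a fixed point $(0,U_0,\alpha U_0)$, where $U_0>0$ satisfies $\epsilon(\alpha-1)^2\alpha^dU_0^{d+1}=k$, and it is smooth nearby. The covector $d\tau$ is an eigenvector of the transposed linearisation, with positive eigenvalue. It therefore does not vanish on the unstable subspace, and so the unstable manifold contains an orbit with $\tau>0$. This gives a solution with $u\sim U_0r^\alpha$ and $u'\sim\alpha U_0r^{\alpha-1}$ as $r\to0$.

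Near $r=0$, the hypersurface $\partial K$ is $C^1$. Away from the surface $S=\{r=s=0\}$, it is smooth with $A>0$. Since $\alpha<2$, it has no inner tangent along $S$, and by Lemma 2.1 it is convex. The second fundamental form of $S$ in the direction $\partial_s$ is $\epsilon\,dt^2$. Every outer tangent at a point of $S$ therefore satisfies $A(\partial_x,\partial_x)\leqslant0$. Thus $\partial K$ is a weak solution with singular set $S$.

A geodesic segment in $\partial K$ would have to lie in $S$, with $t$ constant. However, these curves are horocycles of the induced metric $e^{-2t}dx^2+dt^2$, and are not geodesics. $\square$

**Proof of Theorem 1.4 (ii):** Let $\chi\geqslant0$ be smooth, even and supported in $[-1,1]$, with $\int_0^1\chi=n$. For small $r_0>0$, define $f$ by
$$f''=(1+\chi(r/r_0))f,\qquad f(0)=1,\qquad f'(0)=0.$$
Consider the complete metric $dr^2+\sinh^2r\,d\theta^2+f(r)^2g_{\mathbb H^{n-1}}$ on $\mathbb R^2\times\mathbb H^{n-1}$, and set $\mu=f'/f$. The curvature operator is diagonal, and the coordinate planes have sectional curvatures $-1$, $-f''/f$, $-\mu\coth r$ and $-(1+f'^2)/f^2$. These are bounded. They are at most $-1$, because $\mu\geqslant\tanh r$ and $f'^2-f^2$ is non-decreasing.

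Every tube $\{r=\text{const.}\}$ spans the ideal boundary of $\{r=0\}$, and has constant Gaussian curvature $G(r)=\mu^{n-1}\coth r$. Since $n\geqslant3$, $G$ tends to $0$ as $r\to0$. It tends to $1$ as $r\to\infty$. Moreover, $\mu(r_0)=(n+1)r_0+O(r_0^3)$. For small $r_0$, we thus have $G(r_0)<1$ and
$$(\log G)'(r_0)=\Big(\frac{n-1}{n+1}-1\Big)\frac1{r_0}+O(r_0)<0.$$
The value $k=G(r_0)$ is therefore taken at least three times. $\square$

**Proof of Theorem 1.4 (iii):** Write $\mathbb H^{n+1}$ as $\mathbb H^n\times\mathbb R$ with the metric $g_{\mathbb H^n}+\cosh^2\rho\,dt^2$, where $\rho$ is the distance to the origin. Use Klein coordinates $y=(y',y_n)$ on $\mathbb H^n$. Let $Z=\{y_n\geqslant2|y'|\}$, and let $X$ be the ideal boundary of the convex set $Z\times\mathbb R$. Then $\hat X\subseteq Z\times\mathbb R$, and $\hat X$ contains the axis $\{y=0\}$. For $\alpha=2-2/n$ and $0\leqslant s\leqslant1$, set
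$$w_s=(|y'|^2+s^2)^{\alpha/2}-3s^\alpha,\qquad\Omega_s=\{y_n\geqslant w_s(y')\}.$$
These sets increase with $s$, and $\Omega_1=\mathbb H^n$. The set $N_{1+\sigma}(Z)\setminus\Omega_0$ has compact closure $Y$.

For $s>0$, the boundary of $\Omega_s\times\mathbb R$ has $A>0$. Its Gaussian curvature is
$$(y'\cdot Dw_s-w_s)\det D^2w_s$$
times a smooth, positive function of $(y,Dw_s)$. The displayed expression depends only on $|y'|/s$. It is positive, with a positive limit at infinity. These hypersurfaces therefore have Gaussian curvature at least some fixed $k_0>0$ over $Y$.

Let $k<\min(k_0,\tanh^n1)$, and let $\partial K$ be a solution. By Lemma 8.2, $K\subseteq N_{1+\sigma}(Z)\times\mathbb R$. Let $s$ be least such that $K\subseteq\Omega_s\times\mathbb R$. If $s>0$, then a limit of translates of $K$ along the axis touches the boundary of $\Omega_s\times\mathbb R$ from the inside, at a point over $Y$. This limit contains $\hat X$ and its boundary has curvature at most $k<k_0$, which is impossible. Thus $s=0$. The axis consequently lies in $\partial K$, and all its points are singular. $\square$

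## 10 - Relations to Existing Results.

Theorem 1.1 contains the regularity of convex surfaces which goes back, in Euclidean space, to Alexandrov and Pogorelov, and which is reflected in Labourie's compactness theorem [13].

**Corollary 10.1**

*A convex hypersurface of Gaussian curvature $\psi$ in the weak sense is smooth if either $n=2$, or it is closed and $M$ carries a strictly convex function.*

**Proof:** Suppose that $n=2$ and that $P$ is singular. Since $\mathcal H^1(\operatorname{Sing}(\Sigma))=0$, almost every small sphere about $P$ misses the singular set. The restriction of $d(P,\cdot)^2$ to this set then has a local maximum, contradicting Theorem 1.1 (ii). In the second case the singular set is compact, and (ii) applies directly. $\square$

When $n=2$, the condition of Theorem 1.2 says that $X$ has at least three points. We thus recover the existence and non-existence results of Labourie [12] and Smith [28] for embedded data. Those papers also treat immersed data, which we do not. They prove uniqueness as well, and Theorem 1.4 (ii) shows that this fails in every higher dimension.

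When $M$ is Euclidean, Theorem 1.1 (i) gives a different proof of Mooney's theorem [18] for smooth right hand sides. Proposition 5.1 is then close in spirit to the Alexandrov–Bakelman–Pucci method. It may also be viewed as a dual form of the estimate of McMullen [16] and Schütt & Werner [23] for the part of a convex hypersurface touched by small interior balls.

Finally, Appendix A of [24] proves that limits of smooth solutions are smooth wherever a strictly convex function cuts off a compact cap. In space forms, this follows from the absence of geodesic segments. By Proposition 4.1, the example of Theorem 1.4 (i) is locally such a limit, so the absence of segments does not suffice in variable curvature when $n\geqslant4$. We do not know whether it suffices when $n=3$.
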